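\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ve}{\varepsilon}

\title{Typical small solutions of the nonlinear quantum harmonic oscillator are almost periodic}
\author{Claude}
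\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent\textbf{Abstract}: We consider the nonlinear quantum harmonic oscillator on $\R^d$, $d\ge1$, with a random Hermite multiplier. Every small initial datum of high but finite Sobolev regularity generates, with probability close to one, a global almost periodic solution. For almost every multiplier, most small Gaussian data lie on full dimensional invariant tori. These results follow from an abstract KAM theorem for frequencies of unbounded multiplicity, in which a bound on the total weight of the resonant Fourier modes replaces the Diophantine conditions.

\section{Introduction}

This paper concerns the behaviour for all time of small solutions of
\begin{equation}\label{nls}
\mi u_t+(-\Delta+|x|^2)u+Mu\pm|u|^{2p}u=0,\qquad x\in\R^d,\quad d\ge1,
\end{equation}
where $p$ is a positive integer. The oscillator $T=-\Delta+|x|^2$ has eigenvalues $\lambda_j=2j+d-2$, $j\ge1$, with real eigenspaces $E_j$ of dimension $d_j\le j^{d-1}$. The operator $M$ is a Hermite multiplier:
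\begin{equation}\label{mult}
M\Psi_{j,\iota}=j^{-\kappa}\eta_{j,\iota}\Psi_{j,\iota},\qquad 1\le\iota\le d_j .
\end{equation}
Here $\kappa>0$ is fixed and $(\Psi_{j,\iota})_\iota$ is an orthonormal basis of $E_j$. We draw each $\eta_{j,\iota}$ uniformly from $[-\frac18,\frac18]$ and each basis from the Haar measure, all independently. For $d=1$ the choice of basis plays no role.

Gr\'ebert, Imekraz and Paturel \cite{GIP} proved, for typical multipliers in the tensor basis, that smooth solutions of size $\epsilon$ remain small for times $\epsilon^{-r}$. For infinite times, Gr\'ebert and Thomann \cite{GT} constructed quasi-periodic solutions when $d=1$. When $d\ge2$ the multiplicities $d_j$ are unbounded. Gr\'ebert and Paturel overcame this for the Klein--Gordon equation on spheres \cite{GP1}, whose nonlinearity is smoothing, and for the linear oscillator \cite{GP2}. Liu, Qi and Shi \cite{LQS} then obtained finite dimensional KAM tori for the nonlinear oscillator, using a multiplier of finite rank.

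Finite dimensional tori are exceptional even for the linear equation, whose typical solutions excite every mode. The counterpart of the classical KAM theorem would say that most of the \emph{full dimensional} tori survive, and hence that typical small solutions are almost periodic. We prove this for \eqref{nls}, in every dimension and in Sobolev regularity (Theorem \ref{main}). To our knowledge, the literature contains no infinite dimensional tori for the nonlinear oscillator, even for $d=1$.

For equations on an interval or a torus, almost periodic solutions go back to Bourgain \cite{B96} and P\"oschel \cite{Po}. Bourgain \cite{B05} constructed full dimensional tori of Gevrey regularity for NLS on the circle with a convolution potential; see \cite{CLSY,BMP,Cong,CWW} for extensions. Kuksin \cite{Ku} asked about tori whose actions decay only polynomially, a question taken up for NLS in the recent preprint of Tong and Li \cite{TL}. On the circle, infinite and full dimensional tori with very rapidly decaying actions exist without external parameters \cite{BGR,BP}. The result closest to ours is that of Biasco, Corsi, Gentile and Procesi \cite{BCGP}: for NLS on the circle and most convolution potentials, most small Gevrey data give almost periodic solutions. We borrow their idea of labelling the tori by the initial data.

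Three difficulties have to be resolved.

The first is that the nonlinearity is not smoothing and conserves no momentum. We write it as $P(z)z$, where $P(z)$ is a linear Hamiltonian operator which is bounded in a high norm but depends on $z$ through a lower one. This is a symmetric variant of Bony's decomposition \cite{Bony}. The only gain we use is that $P(z)$ is of size $j^{-\beta}$ on the $j$-th eigenspace. This weak form of the decay exploited in \cite{GP2,LQS} defines a Banach algebra. Our changes of variables preserve this structure and reversibility, and need not be symplectic.

The second is the polynomial decay of the amplitudes, which leaves too many small divisors for the usual Diophantine conditions. We measure Fourier coefficients in $\ell^q$ with a very small $q>0$, and at each step we leave the resonant ones in the perturbation. By Markov's inequality they carry, with high probability, at most a fraction $\rho^2$ of the sum of $q$-th powers. Their $\ell^q$ size is therefore smaller by a factor $\rho^{2/q}$, which outweighs all the losses from small divisors. The use of fractional powers is inspired by Aizenman and Molchanov \cite{AM}. Modes become tangential successively, as in \cite{B96,Po}, and we work on shrinking complex neighbourhoods, as in \cite{Ar}.

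The third is that a full dimensional torus requires the frequencies inside each cluster to be separated, although the nonlinear correction to a cluster may be much larger than the multiplier. We obtain the separation from Weyl's integration formula. This is where the randomness of the bases in \eqref{mult} is used.

Section 2 states the abstract theorem and applies it to \eqref{nls}. Sections 3 and 4 contain the estimates on operators and flows. Section 5 performs one KAM step, Section 6 iterates it, and Section 7 proves the measure estimates. The Appendix collects facts on Hermite functions.

\section{Main results}

\subsection{An abstract KAM theorem}

Let $E_j$, $j\ge1$, be Euclidean spaces of dimension $1\le d_j\le j^{d^*}$, and put $\fL=\{(j,\iota):1\le\iota\le d_j\}$. Let $Y_t$ be the space of pairs $z=(z^+,z^-)$ of sequences $z_j^\pm\in E_j\otimes\mathbb C$ with
\[
\|z\|_t^2=\sum_j j^{2t}\big(|z_j^+|^2+|z_j^-|^2\big)<\infty .
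\]
We call $z$ \emph{real} if $z^-=\overline{z^+}$. Write $\pi_j^\pm$ for the projection onto $z^\pm_j$, and set
\[
\pi_j=\pi_j^++\pi_j^-,\qquad \cJ z=(\mi z^+,-\mi z^-),\qquad Rz=(z^-,z^+).
\]
Let $T=\sum\lambda_j\pi_j$, where $1\le\lambda_1<\lambda_2<\cdots$ are integers and $\lambda_j=O(j)$.

Let $\cB$ be the space of sequences $M=(M_j)$ of complex symmetric operators on $E_j\otimes\mathbb C$ with $\|M\|=\sup_j\|M_j\|<\infty$. They act in the same way on $z^+$ and $z^-$. Formula \eqref{mult} defines a probability measure $\PP$ on the compact set
\[
\cD=\{M\in\cB:\ M_j\text{ is real and }\|M_j\|\le j^{-\kappa}/8\text{ for all }j\}.
\]
Given $s$ and $\beta$, let $\cM$ be the space of operators on $Y_0$ with
\begin{equation}\label{norm}
|P|=\max\Big\{\|P\|_{Y_0\to Y_0},\ \|P\|_{Y_s\to Y_s},\ \sup_j j^\beta\|P\pi_j\|_{Y_0\to Y_0}\Big\}<\infty .
\end{equation}
Let $\mathfrak{sp}$ be the real Lie algebra of operators
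$\left(\begin{smallmatrix}P_1&P_2\\ \overline{P_2}&\overline{P_1}\end{smallmatrix}\right)$
with $P_1$ skew-adjoint and $P_2$ symmetric. A holomorphic $\cM$-valued function $P$ is \emph{admissible} if it takes values in $\mathfrak{sp}$ at real points and $P(Rz)=-RP(z)R$.

Given orthonormal bases $(e_a)_{a\in\fL}$ of the spaces $E_j$, with coordinates $z^\pm_a$, put $(g_\theta z)_a^\pm=e^{\pm\mi\theta_a}z_a^\pm$ for $\theta\in\mathbb T^{\fL}$. For $c\in Y_s$, the flat torus $\mathcal T_c=\{g_\theta c:\theta\in\mathbb T^\fL\}$ is compact in $Y_s$.

\begin{thm}\label{kam}
Let $0<\beta\le\min\{1,\kappa\}$. There are $q,\delta_*\in(0,1)$ and $\sigma\ge1$, depending only on $d^*,\kappa,\beta$, with the following property. Let $s\ge2\sigma$ and $0<\delta<\delta_*$, and consider
\begin{equation}\label{sys}
\dot z=\big(\cJ(T+M)+P(z)\big)z,
\end{equation}
where $P$ is admissible and $|P|\le\delta$ on the unit ball of $Y_{s-2\sigma}$. Let $\cU\subset Y_s$ be a compact set of real points of norm at most $\delta$. Then there is a Borel set $\mathcal G\subset\cD\times\cU$ such that:

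(1) For every $u\in\cU$ we have $\PP\{M:(M,u)\notin\mathcal G\}\le\delta^{q/3}$.

(2) For each $(M,u)\in\mathcal G$ there is a real $W\in\cB$ with $|W|\le\delta^q$, whose sum with $T+M$ has rationally independent eigenvalues $\omega_a$ and real orthonormal eigenvectors $e_a\in E_j$, $a=(j,\iota)\in\fL$. There are also a real $c\in Y_s$ and a continuous map $\Phi:\mathcal T_c\to Y_s$ such that $\Phi(c)=u$ and
\[
t\mapsto\Phi(g_{\theta+t\omega}c)
\]
is a real solution of \eqref{sys} for every $\theta$. Moreover $\|\Phi(z)-z\|_s\le\delta^q\|z\|_s$, and $\Phi-\id$ is $\delta^q$-Lipschitz for the norm of $Y_{s-\sigma}$.

(3) Let $\mathfrak m$ be a Borel probability measure on the real points of $Y_s$ which is quasi-invariant under translation by $(e,e)$ for all $e\in E_j$, $j\ge1$. Then, for every $M$, we have $c^+_a\neq0$ for all $a\in\fL$ and $\mathfrak m$-almost every $u$ with $(M,u)\in\mathcal G$.
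\end{thm}

We call $\Phi(\mathcal T_c)$ a \emph{KAM torus}, and say that it is \emph{full dimensional} if no $c_a^+$ vanishes. By (2), $\Phi$ is a homeomorphism onto its image. Each solution on the torus is almost periodic in $Y_s$ in Bohr's sense, because $\theta\mapsto\Phi(g_\theta c)$ is continuous on a compact group. By Kronecker's theorem, it is dense in the torus.

\subsection{Application to the nonlinear quantum harmonic oscillator}

Now let $E_j$ be the Hermite eigenspaces, so that $d^*=d-1$. Then $Y_t=\cH^t\times\cH^t$, where $\cH^t=D(T^t)$. Take $\beta=\min\{\frac1{24},\kappa\}$, and let $q,\sigma$ be given by Theorem \ref{kam}. With $z=(u,\bar u)$, equation \eqref{nls} reads
\[
\dot z=\cJ(T+M)z+\cJ R\nabla H(z),\qquad H(z)=\pm\frac1{p+1}\int_{\R^d}(z^+z^-)^{p+1}dx .
\]
The gradient refers to the bilinear pairing $\langle v,w\rangle=\int(v^+w^++v^-w^-)\,dx$.

\begin{lem}\label{para}
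If $s\ge s_*:=4\sigma+2d+3$, then $\cJ R\nabla H(z)=P(z)z$, where $P:Y_{s-2\sigma}\to\cM$ is a bounded admissible homogeneous polynomial of degree $2p$.
\end{lem}

\begin{proof}
Put $\ell=2p+2$, let $\mathsf H$ be the symmetric $\ell$-linear form of $H$, and let $\Delta_m=\sum_{2^m\le j<2^{m+1}}\pi_j$ for $m\ge0$. Given $\mathbf m=(m_1,\dots,m_\ell)$, rank the positions $1,\dots,\ell$ by decreasing $m_i$, breaking ties uniformly at random. Pair the first with the second in this ranking, the third with the fourth, and so on. Let $\varpi(\mathbf m)$ be the probability that positions $1$ and $2$ are paired. Define $B(z)$ by
\[
\langle v,B(z)w\rangle=\ell(\ell-1)\sum_{\mathbf m}\varpi(\mathbf m)\,
\mathsf H(\Delta_{m_1}v,\Delta_{m_2}w,\Delta_{m_3}z,\dots,\Delta_{m_\ell}z).
\]
Position $1$ is paired with exactly one of the $\ell-1$ other positions, so the symmetry of $\mathsf H$ gives $B(z)z=\nabla H(z)$. The form is symmetric in $v,w$, and it is real when $z,v,w$ are real. Also $B(Rz)=RB(z)R$. Hence $P=\cJ RB$ has the symmetries required for admissibility. It remains to bound $|B(z)|$ for $\|z\|_{s-2\sigma}\le1$.

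We have $B=\sum_{\mathbf m}\varpi(\mathbf m)\Delta_{m_1}V\Delta_{m_2}$. Here $V=V_{m_3,\dots,m_\ell}$ is a $2\times2$ matrix whose entries are linear combinations of products $\prod_{i\ge3}\Delta_{m_i}z^\pm$. Put $t_0=s-2\sigma-d$ and $\bar m=\max_{i\ge3}m_i$. By \eqref{bern},
\begin{equation}\label{V}
\|\langle x\rangle\partial^\alpha V\|_{L^\infty}\le C_\alpha2^{\bar m|\alpha|/2}\prod_{i\ge3}2^{-t_0m_i}.
\end{equation}
We claim that, whenever $\varpi(\mathbf m)\ne0$,
\begin{equation}\label{off}
\|\Delta_{m_1}V\Delta_{m_2}\|_{Y_0\to Y_0}\le C2^{-(s+1)|m_1-m_2|}\prod_{i\ge3}2^{-m_i}.
\end{equation}
By duality we may assume $m_1\ge m_2$. If $m_2\ge\bar m$, then \eqref{V}, \eqref{equiv} and the Leibniz rule give
\[
\|V\Delta_{m_2}w\|_l\le C2^{lm_2}\prod_{i\ge3}2^{-t_0m_i}\|w\|_0,\qquad l=\lceil s+1\rceil,
\]
which implies \eqref{off}. Otherwise positions $1$ and $2$ are not the top pair, so two of $m_3,\dots,m_\ell$ are at least $m_1$. Then \eqref{off} follows from \eqref{V} with $\alpha=0$, since $2(t_0-1)\ge s+1$.

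Summing \eqref{off} gives $\|\Delta_{m_1}B\Delta_{m_2}\|\le C2^{-(s+1)|m_1-m_2|}$. By Schur's test, $B$ is bounded on $Y_0$ and on $Y_s$. Further, \eqref{V} and Lemma \ref{loc} give $\|\Delta_{m_1}B\pi_j\|\le Cj^{-1/12}$. For $2^{m_2}\le j<2^{m_2+1}$, take the geometric mean of the two bounds and sum over $m_1$. This yields $\|B\pi_j\|\le Cj^{-1/24}$.
\end{proof}

\begin{thm}\label{main}
Let $d,p\ge1$ and $\kappa>0$. There are $s_*,\alpha>0$, depending only on $d$ and $\kappa$, such that the following holds for every $s\ge s_*$ and for either sign in \eqref{nls}.

(1) Let $0<\epsilon<\epsilon_*(d,\kappa,p,s)$, and let $u_0$ be any function with $\|u_0\|_{\cH^s}\le\epsilon$. For $M$ outside a set of probability at most $\epsilon^\alpha$, the solution of \eqref{nls} with $u(0)=u_0$ is global, almost periodic in $\cH^s$, and dense in a KAM torus. There are a real orthonormal eigenbasis $(e_a)$ of $T$, coefficients $c_a\in\mathbb C$ and rationally independent frequencies $\omega_a$ such that
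\[
\sup_{t\in\R}\Big\|u(t)-\sum_{a\in\fL}c_ae^{\mi\omega_at}e_a\Big\|_{\cH^s}\le\epsilon^\alpha\|u_0\|_{\cH^s}.
\]

(2) Let $\mathfrak m$ be the law of a random function $v$ whose coefficients in a fixed Hermite basis are independent centred circular complex Gaussians with positive variances. Assume $\mathbb E\|v\|_{\cH^s}^2<\infty$. For $\PP$-almost every $M$ and all sufficiently small $\epsilon\in\{2^{-l}:l\in\mathbb N\}$, the datum $\epsilon v$ lies on a full dimensional KAM torus of \eqref{nls}, except for a set of $v$ of $\mathfrak m$-measure at most $\epsilon^{\alpha/4}$.
\end{thm}

\begin{proof}
In the variable $z=\epsilon^{-1/2}(u,\bar u)$, the data have norm at most $\delta=2\sqrt\epsilon$. By Lemma \ref{para}, the equation has the form \eqref{sys} with $|P|\le C\epsilon^p\le\delta$ on the unit ball. Theorem \ref{kam} gives (1) with $\alpha=q/7$. The solution is unique in $C(\R,\cH^s)$ by Gronwall's inequality in $L^2$, since $\cH^s\subset L^\infty$.

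For (2), choose a compact subset of the ball of radius $\sqrt\epsilon$ in $\cH^s$ which contains $\epsilon v$ with probability at least $1-C\epsilon$. Apply Theorem \ref{kam} to it, with $\sqrt\epsilon$ in place of $\epsilon$ in the above scaling. The Gaussian measure has the required quasi-invariance. By Fubini's theorem, the exceptional pairs $(M,v)$ lie in a Borel set of measure at most $2\epsilon^{\alpha/2}$. Markov's inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

\begin{Remark}
The variances $j^{-2s-2d}$ are allowed in (2). In that case $v\notin\cH^{s+d}$ almost surely, so the tori obtained have only finite regularity.
\end{Remark}

\begin{Remark}
The threshold $s_*$ is explicit but very large. The proof needs infinitely many parameters, and for $d\ge2$ it does not cover multipliers that are diagonal in a basis prescribed in advance. We also do not claim that $\Phi$ is symplectic in the sense of \cite{BP}, or that it obeys the mode by mode bounds of \cite{B05}.
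\end{Remark}

\section{Estimates on operator norms}

From now until the Appendix, $C$ denotes constants depending only on $d^*,\kappa,\beta$. Put $s_0=s-2\sigma$ and $s_1=s-\sigma$. For $J\ge1$ define an equivalent norm on $Y_{s_0}$ by
\[
\|z\|_{[J]}^2=\sum_jw_j^2\|\pi_jz\|_0^2,\qquad w_j=j^{s_0}\min\{j,J\}^\sigma .
\]
Then $\|z\|_{s_0}\le\|z\|_{[J]}\le\min\{\|z\|_{s_1},J^\sigma\|z\|_{s_0}\}$.

\begin{lem}\label{alg}
(1) $\cM$ is a Banach algebra. If $D$ is bounded on $Y_0$ and commutes with every $\pi_j$, then $|DP|,|PD|\le\|D\||P|$. For $W\in\cB$ one has $|W|=\sup_jj^\beta\|W_j\|$.

(2) $\|Pz\|_t\le|P|\|z\|_t$ for $0\le t\le s$, and $\|Pz\|_{[J]}\le2|P|\|z\|_{[J]}$.
\end{lem}

\begin{proof}
Part (1) is immediate from \eqref{norm}, and the first bound in (2) follows by interpolation. For the second, split $z=z'+z''$ into the blocks $j\le J$ and $j>J$. Then
\[
\|Pz\|_{[J]}\le\|Pz'\|_{s_1}+J^\sigma\|Pz''\|_{s_0}\le|P|\big(\|z'\|_{[J]}+\|z''\|_{[J]}\big).\qedhere
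\]
\end{proof}

The next lemma uses the device of \cite{BDM}. Its constant does not depend on the multiplicities.

\begin{lem}\label{syl}
Let $K$ be self-adjoint on $Y_0$ and commute with every $\pi_j$. Use an eigenbasis of $K$ adapted to the blocks, with eigenvalues $\nu_a$. Let $\Omega\in\R$, $\gamma>0$, and let $P\in\cM$ satisfy $P_{ab}=0$ whenever $|\Omega-\nu_a+\nu_b|<\gamma$. Then $\mi\Omega S-[\mi K,S]=P$ has a unique solution with the same vanishing entries, and $|S|\le C\gamma^{-1}|P|$.
\end{lem}

\begin{proof}
A smooth function equal to $1/(\mi x)$ for $|x|\ge1$ belongs to $H^1(\R)$. It therefore equals $\int\psi(t)e^{\mi tx}dt$ for some $\psi\in L^1$. Comparing matrix entries shows that
\[
S=\int_\R\psi(\gamma t)e^{\mi t\Omega}e^{-\mi tK}Pe^{\mi tK}dt ,
\]
where the integral converges strongly. Conjugation by $e^{\mi tK}$ preserves each of the three norms in \eqref{norm}.
\end{proof}

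\section{Lie bracket and flow}

\subsection{Tubes and normal forms}

Fix $J\ge1$ and orthonormal bases of $E_1,\dots,E_{j_0}$, where $j_0\ge0$. These blocks are called \emph{tangential} and the others \emph{normal}. Let $\Pi=\sum_{j\le j_0}\pi_j$, and let $G$ be the group of rotations $g_\theta$ of the tangential coordinates. We consider points $y=(M,z)\in\cB\times Y_{s_0}$ with the norm $\max\{\|M\|,\|z\|_{[J]}\}$. The maps $\Pi,R,g_\theta$ act on $y$ through $z$, and $D$ denotes the derivative in $z$.

Let $y^\circ=(M^\circ,z^\circ)=\Pi y^\circ$ be real, with $M^\circ\in\cD$ and $\|z^\circ\|_s\le1$. The \emph{tube} with centre $y^\circ$ and radius $r\le1$ is
\[
\cO(r)=\{y:\operatorname{dist}(y,Gy^\circ)<r\}.
\]
For real $y$ we have $R\Pi y\in G\Pi y$. Thus the tube is mapped into itself by $G$, $\Pi$ and $R$. Since it is connected, the identity theorem shows that
\begin{equation}\label{even}
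f(Ry)=f(y)\quad\text{for every $G$-invariant holomorphic function $f$ of $\Pi y$.}
\end{equation}
By Cauchy's estimate, a holomorphic function bounded by $1$ on $\cO(r)$ is $C/(r-r')$-Lipschitz on $\cO(r')$. (For points further apart than $(r-r')/2$, use the bound itself.)

Admissibility of a function of $y$ is defined as before. A \emph{generator} $S$ satisfies the same conditions, except that $S(Ry)=RS(y)R$. A \emph{normal form} is a function
\[
N=\cJ A,\qquad A(y)=T+M+W(y),
\]
such that $A(y)$ is diagonal on the tangential blocks, and $W$ is a $G$-invariant holomorphic function of $\Pi y$ with values in $\cB$, real at real points, with $|W|\le\frac18$. The tangential diagonal entries of $A(y)$ form the frequency vector $\omega(y)$.

The Fourier coefficients of an $\cM$-valued function $F$ are
\[
\widehat F_k(y)=\int_Ge^{-\mi k\cdot\theta}g_\theta^{-1}F(g_\theta y)g_\theta\,d\theta ,
\]
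with normalized measure. They have \emph{index} $k$, which means that
\begin{equation}\label{index}
\widehat F_k(g_\theta y)=e^{\mi k\cdot\theta}g_\theta\widehat F_k(y)g_\theta^{-1}.
\end{equation}
If $y\in\cO(r/2)$ and $|\operatorname{Im}\theta|_\infty\le r/10$, then $g_\theta y\in\cO(r)$. Continuing \eqref{index} to such $\theta$, and writing $|k|$ for the $\ell^1$ norm, we get
\begin{equation}\label{decay}
\sup_{\cO(r/2)}|\widehat F_k|\le2e^{-r|k|/10}\sup_{\cO(r)}|\widehat F_k| .
\end{equation}

The terms that cannot be removed will be absorbed into the normal form by the next lemma. Put
\[
[F]=\Pi F\Pi+\sum_{j>j_0}\big(\pi_j^+F\pi_j^++\pi_j^-F\pi_j^-\big),\qquad\text{so that }|[F]|\le2|F| .
\]

\begin{lem}\label{avg}
Let $F$ be an admissible function of $\Pi y$ on $\cO(r)$, of index $0$, and let $j_0\ge1$. Then $[F]z=\cJ W'z$ on $\cO(r/20)$. Here $W'$ is a $G$-invariant holomorphic function of $\Pi y$ with values in $\cB$, real at real points and diagonal on the tangential blocks, and
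\[
|W'|\le Cj_0^\beta r^{-1}\sup_{\cO(r)}|F| .
\]
\end{lem}

\begin{proof}
For $j>j_0$ the block $\pi_j^+F\pi_j^+$ is $G$-invariant. By \eqref{even} and admissibility, it is purely imaginary and skew-adjoint at real points. Hence it equals $\mi W_j'$ with $W'_j$ real symmetric there, and $\pi_j^-F\pi_j^-=-\mi W_j'$. These identities and the symmetry of $W_j'$ extend to complex points.

Let $X=\Pi F\Pi z$, so that $X(g_\theta y)=g_\theta X(y)$. For a tangential index $a=(j,\iota)$ put $W_a'=X_a^+/(\mi z_a^+)$. Note that $w_j|X_a^+|\le C\sup|F|$.

If $w_j|z_a^{\circ+}|\ge r/10$, then $w_j|z_a^+|\ge r/20$ on $\cO(r/20)$, and $|W_a'|\le Cr^{-1}\sup|F|$. Otherwise, take any point of $\cO(r/20)$ and vary only $z_a^\pm$. The bidisc $w_j|z_a^\pm|\le r/3$ contains this point and lies in $\cO(r)$. By equivariance, the Taylor series of $X_a^+$ on it contains only the monomials $(z_a^+)^{l+1}(z_a^-)^l$. Thus $W_a'$ is holomorphic, and Schwarz's lemma gives the same bound.

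The function $W_a'$ is $G$-invariant. From $X(Ry)=-RX(y)$ and \eqref{even} we obtain $X_a^-=-\mi W'_az_a^-$. At real points $X_a^-=\overline{X_a^+}$, so $W_a'$ is real.
\end{proof}

\subsection{Bracket and flow}

Let $\mu\ge0$ be a function of $k$ with $\mu*\mu\le\mu$ and $\sum\mu\le1$. Let $\|F\|_r$ be the least constant such that
\[
\sup_{\cO(r)}|\widehat F_k|\le\|F\|_r\,\mu(k)\quad\text{for all }k .
\]
Then $\sup_{\cO(r)}|F|\le\|F\|_r$. The Lie bracket of the vector fields $S(y)z$ and $F(y)z$ is $\{S,F\}z$, where
\[
\{S,F\}=DF[Sz]-DS[Fz]+FS-SF=:\operatorname{ad}_SF .
\]
If $S$ is a generator and $F$ is admissible, then $\{S,F\}$ is admissible. Identities between vector fields that contain $T$ are understood at points $z\in Y_s$, with values in $Y_{s_0}$.

\begin{lem}\label{flow}
Let $S$ be a generator depending only on $\Pi y$, with $r^{-1}\|S\|_r$ below a small absolute constant. For $|t|\le1$, the flow $\phi^t$ of $Sz$ maps $\cO(r/2)$ into $\cO(3r/4)$ and preserves real points. It has the form $\phi^t(y)=(M,U^t(y)z)$, with $U^t$ holomorphic and $|U^t-I|\le2\|S\|_r$.

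If $F$ is admissible and $N$ is a normal form, then $\phi^1$ pulls $(N+F)z$ back to $(N+F+\{S,N\}+F')z$, where $F'$ is admissible and
\[
\|F'\|_{r/2}\le Cr^{-1}\|S\|_r\big(\|F\|_r+\|\{S,N\}\|_r\big),
\]
provided the right side is finite.
\end{lem}

\begin{proof}
The first assertions follow from Lemma \ref{alg} and the equation $\dot U^t=S(\phi^t)U^t$. The bracket of functions of indices $k$ and $k'$ has index $k+k'$. Hence Cauchy's estimate and $\mu*\mu\le\mu$ give
\[
\|\{S,F\}\|_{r''}\le C(r'-r'')^{-1}\|S\|_{r'}\|F\|_{r'},\qquad r''<r'\le r .
\]
Applying this $l$ times with equal losses of radius, we find $\|\operatorname{ad}_S^lF\|_{3r/4}\le l!\,(Cr^{-1}\|S\|_r)^l\|F\|_r$. Also $\frac d{dt}(\phi^t)^*(Fz)=(\phi^t)^*(\{S,F\}z)$. The same identity holds for $N$, since $t\mapsto U^tz$ is $C^1$ in $Y_s$. Taylor's formula in $t$ now gives
\[
F'=\sum_{l\ge1}\operatorname{ad}_S^l\Big(\frac F{l!}+\frac{\{S,N\}}{(l+1)!}\Big).\qedhere
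\]
\end{proof}

\section{The KAM step}

We fix the constants
\[
\chi=\frac{d^*+1}\beta,\qquad L=2\lceil45\chi^2\rceil,\qquad q=\frac1{40L^2},\qquad
\tau=\frac q{L(2d^*+2+\kappa)},\qquad\sigma=\frac1{q\tau},
\]
and, for $n\ge0$, the parameters
\[
\rho_n=\delta^{qL^n},\quad\ve_n=\rho_n^{40L},\quad J_n=\rho_n^{-\tau},\quad
\gamma_n=\rho_n^{L/2},\quad h_n=\rho_n^{10}\gamma_n,\quad b_n=\sum_{l<n}\rho_l^2 .
\]
Here $\rho_n$ will be the radius of the tube, $\ve_n$ the size of the perturbation, and $\gamma_n$ the threshold for small divisors. The tangential indices are $\fL_0=\emptyset$ and $\fL_n=\{(j,\iota):j\le J_n\}$ for $n\ge1$. The corresponding projections and groups are $\Pi_n$ and $G_n$.

When $n$ is fixed we omit it, and write $+$ for $n+1$. We have $\ve_1=\delta$ and
\begin{equation}\label{rel}
\ve_+=\ve^L=\rho^{1/q}=J^{-\sigma},\qquad\ve\le h^{40},\qquad\rho_+\le\rho^{35}h,\qquad
(\#\fL_+)^2J_+^\kappa\le\rho^{-q}.
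\end{equation}
We take $\delta_*$ so small that positive powers of $\rho$ absorb all the constants $C$.

A \emph{system of level $n$} is a vector field $(N_n+P_n)z$ on a $G_n$-tube $\cO_n=\cO_n(\rho_n)$ for the norm $\|\cdot\|_{[J_n]}$, with centre $y_n^\circ$, subject to two conditions. First, $N_n$ is a normal form with $|W_n|\le b_n$, whose frequencies increase strictly within each tangential block at real points. Second, $P_n$ is admissible and
\begin{equation}\label{lq}
\sum_{k\in\Z^{\fL_n}}\Big(\sup_{\cO_n}|\widehat P_{n,k}|\Big)^q\le\ve_n^q .
\end{equation}

Fix such a system. Write $k\in\Z^{\fL_+}$ as $(k',k'')$, with $k'\in\Z^{\fL_n}$, and define
\[
\mu_0(k)=\ve^{-1}\rho^{1+|k''|}\sup_{\cO_n}|\widehat P_{k'}|,\qquad
\mu(k)=\frac1{16}e^{-\rho|k|/10}\sum_{l\ge1}\frac{\mu_0^{*l}(k)}{l^2}.
\]
By \eqref{rel} and \eqref{lq}, $\sum\mu_0^q\le\rho^q\big(\frac{1+\rho^q}{1-\rho^q}\big)^{\#\fL_+}\le\frac12$. The sum of $q$-th powers is subadditive, and submultiplicative under convolution. Also $\sum_{0<i<l}i^{-2}(l-i)^{-2}\le16\,l^{-2}$. Therefore
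\begin{equation}\label{mu}
\mu*\mu\le\mu,\qquad\sum_k\big(e^{\rho|k|/10}\mu(k)\big)^q\le1 .
\end{equation}

Let $y^*=(M^*,z^*)$ be a real point with
\begin{equation}\label{star}
M^*\in\cD,\qquad\|z^*\|_s\le1,\qquad\|y^*-y^\circ\|\le\rho/4,\qquad\|(1-\Pi)z^*\|_{s_1}\le\ve_+ .
\end{equation}
The weight $\mu$ does not depend on $y^*$; this is essential in Section 7. Let $\omega^*\in\R^{\fL_+}$ list the eigenvalues of $A(y^*)$ in the blocks $j\le J_+$, in increasing order within each block. Let $\Lambda^*$ consist of $0$ and the numbers $\pm\nu$, where $\nu$ is an eigenvalue of $A(y^*)$ in a block $j>J_+$. A vector $k\in\Z^{\fL_+}$ with $0<|k|\le\rho^{-2}$ is \emph{resonant} at $y^*$ if
\[
|k\cdot\omega^*+\nu+\nu'|<\gamma\quad\text{for some }\nu,\nu'\in\Lambda^* .
\]
Writing $1_a$ for the coordinate vectors, we assume only that
\begin{equation}\label{NR}
\text{no vector }1_{(j,\iota+1)}-1_{(j,\iota)}\text{ is resonant},\qquad
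\sum_{k\text{ resonant}}\mu(k)^q\le\rho^2 .
\end{equation}

The \emph{new blocks} are those that are tangential at level $n+1$ but not at level $n$. In them we choose real orthonormal eigenvectors $e_a$ of $A(y^*)$, in increasing order of the eigenvalues. This defines $G_+$. Put $y_+^\circ=\Pi_+y^*$. Let $\cW(r)$ be the $G_+$-tube with centre $y_+^\circ$ for the \emph{old} norm $\|\cdot\|_{[J]}$. Set $r_l=100^{-l}h$ and $r_*=r_{2L}$. Then $\cO_+\subset\cW(\rho_+)\subset\cW(r_*/4)$.

\begin{prop}\label{step}
Under \eqref{star} and \eqref{NR}, there is a holomorphic map $\Phi_n:\cW(r_*)\to\cO_n$, preserving real points, which pulls the given system back to a system of level $n+1$ on $\cO_+$. It has a holomorphic right inverse $\Psi_n$ on $\cW(r_*/2)$, which also preserves real points. Moreover
\[
\Phi_n(y)=(M,(O+Q^+)z),\qquad\Psi_n(y)=(M,(O^{-1}+Q^-)z),\qquad A_+=O^{-1}AO+W',
\]
where $O,Q^\pm,W'$ are holomorphic functions of $y$ with
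\[
|O^{\pm1}-I|\le\rho^7,\qquad|Q^\pm|,\ |W'|\le\ve^{1/2}.
\]
The operator $O$ depends only on $\Pi y$. It is block diagonal, complex orthogonal, real at real points, and equal to $I$ outside the new blocks.
\end{prop}

The proof occupies the rest of this section.

\subsection{New tangential modes}

Consider the points $y$ for which $\Pi y$ is within $2h$ of $G\Pi y^*$. By invariance and Cauchy's estimate, $\|A(y)-A(y^*)\|\le Ch/\rho$. By \eqref{NR}, the eigenvalues $\omega_a^*$ of a block are $\gamma$-separated. For $a$ in a new block, let $\mathsf P_a(y)$ be the Riesz projection of that block of $A(y)$ for the circle of radius $\gamma/2$ about $\omega_a^*$. It is symmetric, has rank one, and is within $Ch/(\rho\gamma)=C\rho^9$ of $e_a\otimes e_a$. Define
\[
O(y)e_a=\frac{\mathsf P_a(y)e_a}{(e_a\cdot\mathsf P_a(y)e_a)^{1/2}},
\]
and let $O=I$ on the other blocks. Then $O$ is $G$-invariant and, by \eqref{rel}, has all the stated properties. Also $|DO|\le h^{-1}$ when $\Pi y$ is within $h$ of $G\Pi y^*$.

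Since $DO[Nz]=0$, the map $y\mapsto\tilde y=(M,O(y)z)$ pulls the system back to $(N^{(0)}+P^{(0)})z$, where
\[
N^{(0)}=\cJ A^{(0)},\qquad A^{(0)}=O^{-1}AO,\qquad
P^{(0)}(y)=O^{-1}P(\tilde y)O-O^{-1}DO[P(\tilde y)Oz].
\]
Here $N^{(0)}$ is a normal form for $G_+$ on $\cW(h)$, and $P^{(0)}$ is admissible by \eqref{even}. We have
\begin{equation}\label{A0}
|A^{(0)}-A|\le C\rho^7,\qquad\|A^{(0)}(y)-A(y^*)\|\le Ch/\rho .
\end{equation}
The second bound holds because a perturbation of a self-adjoint matrix has its spectrum within the norm of the perturbation from the original spectrum.

Write $v=(\Pi_+-\Pi)z$ and $\zeta=(1-\Pi_+)z$. Suppose that $\Pi y$ is within $h$ of $G\Pi y^*$ and that $\|v\|_{[J]},\|\zeta\|_{[J]}<\rho/16$. Then $\tilde y\in\cO_n(\rho/2)$. By \eqref{decay}, the coefficient of $P^{(0)}$ of index $k'$ for the group $G$ is bounded on this set by
\[
K_{k'}=Ch^{-1}e^{-\rho|k'|/10}\sup_{\cO_n}|\widehat P_{k'}| .
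\]
Expand this coefficient in homogeneous polynomials of $v$. On $\cW(h)$ we have $\|v\|_{[J]}\le2h$, so the term of degree $l$ is at most $K_{k'}\rho^{2l}$. Conjugation by $g_\theta$ changes a Fourier index by at most $2$ in norm. Hence only the terms with $l\ge|k''|-2$ contribute to the index $(k',k'')$, and
\[
\sup_{\cW(h)}|\widehat P^{(0)}_k|\le2K_{k'}\rho^{2|k''|-4}\le Ch^{-1}\rho^{-5}\ve\,\mu(k).
\]
For the rest of this section, the norms $\|\cdot\|_r$ of operator valued functions and the operation $[\,\cdot\,]$ refer to $G_+$, the tubes $\cW(r)$ and the weight $\mu$. We have shown that
\begin{equation}\label{P0}
\|P^{(0)}\|_{r_0}\le\ve h^{-2}.
\end{equation}

\subsection{Homological equation}

Let $\mathcal K$ consist of $0$ and the non-resonant $k$ with $0<|k|\le\rho^{-2}$. Define the cut-off
\[
\Gamma F(y)=\sum_{k\in\mathcal K}\widehat F_k(\Pi_+y).
\]
It is a projection of norm at most one. It preserves admissibility because $\mathcal K=-\mathcal K$. We shall construct systems $(N^{(l)}+P^{(l)})z$ on $\cW(r_l)$, for $l\le2L$, such that
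\begin{equation}\label{inner}
\|\Gamma P^{(l)}\|_{r_l}\le\ve^{1+l/2}h^{-2},\qquad\|P^{(l)}\|_{r_l}\le\ve h^{-9},\qquad|A^{(l)}-A^{(0)}|\le\ve^{1/2}.
\end{equation}
Assume \eqref{inner} up to some $l<2L$, and abbreviate $\mathsf N=N^{(l)}$, $F=P^{(l)}$, $r=r_l$. If $S_k$ is a function of $\Pi_+y$ of index $k$, differentiation of \eqref{index} gives
\begin{equation}\label{SN}
\{S_k,\mathsf N\}=-\cL_kS_k+\Theta S_k+D\mathsf N[S_k\zeta],
\end{equation}
where, with $\omega(y)$ the frequency vector of $\mathsf N$,
\[
\cL_kS=\mi k\cdot\omega(y)S-[(1-\Pi_+)\mathsf N(y),S],\qquad\Theta S=D\mathsf N[S\Pi_+z].
\]

\emph{Inversion of $\cL_k$.} First replace $\mathsf N(y)$ by $\cJ A(y^*)$. For $k\in\mathcal K\setminus\{0\}$, Lemma \ref{syl} gives an inverse on $\cM$ of norm at most $C/\gamma$. For $k=0$ we work on the subspace $\{[S]=0\}$, which $\cL_0$ preserves for every $y$. There the divisors are at least $\frac12$, because the $j$-th block of $A(y^*)$ is within $\frac14$ of the integer $\lambda_j$. By \eqref{A0} and \eqref{inner}, returning to $\mathsf N(y)$ changes $\cL_k$ by an operator of norm at most $C\rho^{-2}h/\rho=C\rho^7\gamma$. A Neumann series then gives $\|\cL_k^{-1}\|\le C/\gamma$, holomorphically in $y$. The inverse preserves the index.

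\emph{The term $\Theta$.} It preserves the index, and $\|\Theta S\|_{r/2}\le Ch^{-1}\|S\|_{r/2}$. Let $k\ne0$. The operator $\Theta S$ is block diagonal, and on the tangential blocks it equals $\cJ$ times a diagonal matrix. The same is true of $\cL_k^{-1}\Theta S$. Thus $(\cL_k^{-1}\Theta S)\Pi_+z$ is a complex linear combination of infinitesimal rotations, and $D\mathsf N$ annihilates it. Consequently
\[
\Theta\cL_k^{-1}\Theta=0 .
\]
Also $\Theta S=0$ if $[S]=0$, since $\mathsf N$ depends only on $\Pi_+y$.

Write $F_k=\widehat F_k(\Pi_+y)$, and define $S=\sum_{k\in\mathcal K}S_k$ by
\[
S_0=\cL_0^{-1}(F_0-[F_0]),\qquad S_k=(\cL_k^{-1}+\cL_k^{-1}\Theta\cL_k^{-1})F_k\quad(k\ne0).
\]
By \eqref{SN},
\begin{equation}\label{hom}
\{S,\mathsf N\}+\Gamma F=[F_0]+D\mathsf N[S\zeta].
\end{equation}
Each $\cL_k$ acts separately on the finite dimensional blocks $\pi_iS\pi_j$, and $\Theta\cL_k^{-1}\Theta=0$. Hence $S$ is the only solution of \eqref{hom} that depends on $\Pi_+y$ alone, has indices in $\mathcal K$ and satisfies $[S_0]=0$. The involutions that define generators map such solutions to such solutions, so $S$ is a generator. The bounds above give
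\begin{equation}\label{S}
\|S\|_{r/2}\le h^{-3}\|\Gamma F\|_r,\qquad
\|D\mathsf N[S\zeta]\|_{r/2},\ \|\{S,\mathsf N\}\|_{r/2}\le h^{-5}\|\Gamma F\|_r .
\end{equation}

\subsection{New system}

Let $\phi_l$ be the time one map of $Sz$. By Lemma \ref{avg}, $[F_0]z=\cJ W'_lz$ with $|W_l'|\le h^{-2}\|\Gamma F\|_r$. By Lemma \ref{flow}, \eqref{hom} and \eqref{S}, the pull-back of the system by $\phi_l$ is given on $\cW(r_{l+1})$ by
\[
N^{(l+1)}=\mathsf N+\cJ W_l',\qquad P^{(l+1)}=F-\Gamma F+D\mathsf N[S\zeta]+F',
\]
with $\|F'\|_{r/4}\le h^{-10}\|F\|_r\|\Gamma F\|_r$. The cut-off $\Gamma$ annihilates $F-\Gamma F$ and $D\mathsf N[S\zeta]$. Since $\ve h^{-19}\le\ve^{1/2}$, we obtain
\[
\|\Gamma P^{(l+1)}\|_{r_{l+1}}\le\ve^{1/2}\|\Gamma P^{(l)}\|_{r_l},\qquad
\|P^{(l+1)}\|_{r_{l+1}}\le\|P^{(l)}\|_{r_l}+h^{-6}\|\Gamma P^{(l)}\|_{r_l}.
\]
Starting from \eqref{P0} and summing the increments proves \eqref{inner} for all $l\le2L$.

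Let $\Phi_n$ be $\phi_0\circ\dots\circ\phi_{2L-1}$ followed by $y\mapsto\tilde y$. The inverse of the last map is $y\mapsto(M,O(y)^{-1}z)$, which moves points of $\cW(h)$ by at most $C\rho^7h$. The maps $\phi_l^{\pm1}$ multiply $z$ by operators within $2\ve h^{-5}$ of $I$. All these displacements are much smaller than $r_*$. Hence the composition $\Psi_n$ of the inverses is defined on $\cW(r_*/2)$, and $|Q^\pm|\le\ve h^{-7}\le\ve^{1/2}$.

Put $N_+=N^{(2L)}$ and $P_+=P^{(2L)}$. By \eqref{A0} and \eqref{inner}, $|W_+|\le b_+$. The new frequencies are within $Ch/\rho<\gamma/2$ of $\omega^*$, so they increase strictly within each block.

It remains to prove \eqref{lq}. On $\cO_+$ we have
\[
\|\zeta\|_{[J]}=(J/J_+)^\sigma\|\zeta\|_{[J_+]}\le\ve_+\rho_+ .
\]
Since $\|P_+\|_{r_*}\le1$, Cauchy's estimate gives $|\widehat P_{+,k}(y)-\widehat P_{+,k}(\Pi_+y)|\le\rho\ve_+\mu(k)$. By \eqref{inner}, $\|\Gamma P_+\|_{r_*}\le\rho\ve_+$. Hence
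\[
\sup_{\cO_+}|\widehat P_{+,k}|\le2\rho\ve_+\mu(k)+\mathbf 1_{k\notin\mathcal K}\,\mu(k).
\]
Raise this to the power $q$ and sum, using \eqref{mu} and \eqref{NR}. The result is at most
\[
(2\rho)^q\ve_+^q+\rho^2+e^{-q/(10\rho)}\le\rho=\ve_+^q .
\]
This proves Proposition \ref{step}.\qed

\section{Iteration and convergence}

\subsection{Iteration lemma}

We regard $\xi=(M,u)\in\cB\times Y_s$ as a parameter, with the maximum norm. Fix reference orthonormal bases of the $E_j$. By compactness there are increasing integers $K_n\ge J_{n+1}$ such that the blocks $j>K_n$ of any point of $\cD\times\cU$ have total norm less than $\rho_n^2/100$. Let $\ell_n$ be the largest power of $\frac12$ not exceeding $\rho_n^2/100$.

For $j\le K_n$, divide the range of each independent entry of $M_j$ by a half-open grid of mesh $\ell_n/d_j$. Divide the range of each real coordinate of $u_j^+$ by a grid of mesh $\ell_n/(d_jj^{s+1})$. All grids contain $0$. We obtain nested finite Borel partitions of $\cD\times\cU$ into \emph{cells of level $n$}, of diameter at most $\rho_n^2/10$.

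A \emph{chart} for a cell of level $n$ consists of a point $\xi_n$ of the cell, a system of level $n$, and two maps $c_n,\Xi_n$. These maps are holomorphic on the complex ball $\mathcal V_n=\{\|\xi-\xi_n\|<\rho_n^2\}$ and real at real points. The vector $c_n(\xi)\in Y_s$ represents the initial datum in the current coordinates, and satisfies
\begin{equation}\label{c}
\|c_n(\xi)\|_s\le e^{b_n}\|u\|_s\le\tfrac12,\qquad\|(M,c_n(\xi))-y_n^\circ\|\le\rho_n/4 ,
\end{equation}
the last norm being that of the tube $\cO_n$. The operator $\Xi_n(\xi)$ records the diagonalizations performed so far. It is block diagonal and complex orthogonal, equals $I$ on the normal blocks, and has $\|\Xi_n^{\pm1}\|\le2$. Finally, we require
\begin{equation}\label{F}
\|\partial_MF_n-\id\|_{\cB\to\cB}\le b_n,\qquad\text{where }F_n(\xi)=\Xi_nA_n(M,c_n(\xi))\Xi_n^{-1}-T .
\end{equation}

Every cell of level $0$ has a chart. Take any $\xi_0=(M^\circ,u^\circ)$ in it, the system \eqref{sys}, $y_0^\circ=(M^\circ,0)$, $c_0(\xi)=u$ and $\Xi_0=I$.

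For $\xi$ in a cell with a chart, the point $(M,c_n(\xi))$ satisfies \eqref{star}. The last condition there follows from $J_n^{-\sigma}=\ve_{n+1}$ if $n\ge1$, and from $\|u\|_s\le\delta=\ve_1$ if $n=0$.

\begin{lem}\label{iter}
Let $\xi^*=(M^*,u^*)$ belong to a cell of level $n$ with a chart, and suppose that $y^*=(M^*,c_n(\xi^*))$ satisfies \eqref{NR}. Then the cell of level $n+1$ containing $\xi^*$ has a chart, with $\xi_{n+1}=\xi^*$ and the system given by Proposition \ref{step}. On this cell,
\begin{equation}\label{cc}
\Phi_n(M,c_{n+1})=(M,c_n),\qquad\|c_{n+1}-c_n\|_s\le\rho_n^6,\qquad\|c_{n+1}-c_n\|_{s_1}\le\ve_n^{1/2}.
\end{equation}
For fixed $M$, the map $\Phi_n-\id$ is $\rho_n^6$-Lipschitz in $Y_{s_1}$ on $\{z:(M,z)\in\cO_{n+1},\ \|z\|_s\le1\}$.
\end{lem}

\begin{proof}
Let $\|\xi-\xi^*\|<2\rho_+^2$. Cauchy's estimate gives $\|c_n(\xi)-z^*\|_s\le C\rho_+^2\rho^{-2}\le\rho\rho_+$. By \eqref{star}, both $c_n(\xi)-\Pi_+z^*$ and $(1-\Pi)c_n(\xi)$ have norm at most $2\rho\rho_+$ in $Y_{s_1}$. We may therefore define
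\[
(M,c_{n+1})=\Psi_n(M,c_n),\qquad\Xi_{n+1}=\Xi_n\,O(M,c_n).
\]
The two factors of $\Xi_{n+1}$ act on different blocks, so $\|\Xi_{n+1}^{\pm1}\|\le2$. Moreover
\[
\|c_{n+1}-c_n\|_s\le2\rho^7\|c_n\|_s,\qquad
\|c_{n+1}-c_n\|_{s_1}\le\rho^7\|(1-\Pi)c_n\|_{s_1}+\tfrac12\ve^{1/2}.
\]
This proves \eqref{c} at level $n+1$, and \eqref{cc}.

The function $O^{-1}AO$ depends only on $\Pi y$ and is $Ch^{-1}$-Lipschitz. Also $\Pi(c_{n+1}-c_n)=\Pi Q^-c_n$. Hence $\|F_{n+1}-F_n\|\le C\ve^{1/2}/h$. By Cauchy's estimate, the $M$-derivative of this difference is at most $C\ve^{1/2}h^{-1}\rho_+^{-2}\le\rho^2$ on $\mathcal V_{n+1}$. This proves \eqref{F} at level $n+1$.

Finally, the $z$-component of $\Phi_n(y)-y$ is $(O(y)-I)v+Q^+(y)z$, where $v=(\Pi_+-\Pi)z$. On $\cO_+$ we have $\|v\|_{s_1}\le2\rho_+$. The Lipschitz constant is therefore at most
\[
2\rho^7+Ch^{-1}\rho_++Ch^{-1}\ve^{1/2}\le\rho^6 .\qedhere
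\]
\end{proof}

We \emph{retain} all cells of level $0$. A cell of level $n+1$ is retained if it lies in a retained cell of level $n$ and contains a point $\xi^*$ as in Lemma \ref{iter}. In that case we choose one such point and use the resulting chart. Let $\mathcal G_0$ be the Borel set of points that lie in a retained cell of every level.

\subsection{Convergence}

Fix $\xi=(M,u)\in\mathcal G_0$; we often suppress $M$. The charts determine bases $(e_a)$ of all the $E_j$. By \eqref{cc}, $c_n(\xi)$ converges in $Y_s$ to a real point $c$, and
\begin{equation}\label{clim}
\|c-c_n\|_{s_1}\le2\ve_n^{1/2}.
\end{equation}
Every $g_\theta$, $\theta\in\mathbb T^\fL$, is an isometry which maps $y_n^\circ$ into $G_ny_n^\circ$. By \eqref{c} and \eqref{clim}, it follows that $\mathcal T_c\subset\cO_n(\rho_n/2)$ for all $n$.

The map $\Phi^n=\Phi_0\circ\dots\circ\Phi_{n-1}$ has the form $\Phi^n(z)=U_n(z)z$, where $U_n$ is holomorphic on $\cO_n$ and $|U_n-I|\le\rho_0^6$. Lemma \ref{iter} shows that
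\begin{equation}\label{lip}
\Phi^n-\id\text{ is $\rho_0^5$-Lipschitz in $Y_{s_1}$ on }\cO_n\cap\{\|z\|_s\le\tfrac12\}.
\end{equation}
We have $U_{n+1}=(U_n\circ\Phi_n)(O+Q^+)$, and $\Phi_n$ moves points by at most $C\rho_n^7$. Cauchy's estimate gives $|U_{n+1}-U_n|\le\rho_n^5$ on $\mathcal T_c$. Thus $\Phi^n$ converges in $Y_s$, uniformly on $\mathcal T_c$, to a continuous map $\Phi$. Since $\rho_0=\delta^q$, this map satisfies the two bounds in Theorem \ref{kam}(2). As $\Phi^n(c_n)=u$, \eqref{clim} and \eqref{lip} give $\Phi(c)=u$.

By Proposition \ref{step}, $|A_{n+1}(c)-A_n(c)|\le\rho_n^6$. The limit $A_\infty=T+M+W$ is diagonal in the basis $(e_a)$, and $|W|\le\delta^q$. Denote its entries by $\omega_a$. Blocks that are already tangential change only through the terms $W'$. With \eqref{clim}, this gives
\begin{equation}\label{om}
\big|\omega_a-(A_n(c_n))_{aa}\big|\le\ve_n^{1/4},\qquad a\in\fL_n .
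\end{equation}

Let $z(t)=g_{\theta+t\omega}c$, so that $\dot z=\cJ A_\infty z$ and $A_n(z(t))=A_n(c)$. Let $X$ be the vector field in \eqref{sys}. Then
\[
\frac d{dt}\Phi^n(z)-X(\Phi^n(z))=D\Phi^n(z)\big[\big(\cJ(A_\infty-A_n(c))-P_n(z)\big)z\big].
\]
The right side has norm at most $C\rho_n^{-1}(\rho_n^6+\ve_n)$ in $\|\cdot\|_{[J_n]}$, hence also in $Y_{s_0}$. Integrating in time and letting $n\to\infty$ shows that $\Phi(z(t))$ solves \eqref{sys}.

The functions $c,e_a,\omega_a$ of $\xi$ are Borel. Let $\mathcal G\subset\mathcal G_0$ be the Borel set on which the $\omega_a$ are rationally independent. Part (2) of Theorem \ref{kam} is proved.

\section{Measure estimate}

\subsection{Excluded multipliers}

Fix $n$ and $u\in\cU$. We use Weyl's integration formula \cite[Section 4.1]{AGZ}. For a real symmetric matrix $Z$ with eigenvalues $x_1<x_2<\cdots$, let $\operatorname{Van}(Z)=\prod_{i<i'}(x_{i'}-x_i)$. The formula says that Lebesgue measure equals, up to a constant, $\operatorname{Van}(Z)\,dx$ times the Haar measure of the eigenbasis. In particular, the law of $M_j$ has density proportional to $1/\operatorname{Van}(M_j)$ on $\{\|M_j\|\le j^{-\kappa}/8\}$.

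Call a cell of level $n$ \emph{regular} if it contains a point at which, for all $j\le J_+$, the eigenvalues of $M_j$ are at distance at least $\rho$ from each other and from $\pm j^{-\kappa}/8$. By \eqref{mult} and \eqref{rel},
\begin{equation}\label{irr}
\PP\{(M,u)\text{ lies in a cell that is not regular}\}\le C(\#\fL_+)^2J_+^\kappa\rho\le C\rho^{1-q}.
\end{equation}

Take a regular retained cell, and fix the blocks $M_j$, $j>J_+$. If the remaining slice of the cell is not empty, it is a whole box $\cQ$ in the space $\mathcal S$ of real symmetric $(M_j)_{j\le J_+}$. Its sides are at least $\rho^3$, and $\dim\mathcal S\le\rho^{-q}$. Across $\cQ$ the eigenvalues of $M_j$ move by at most $\rho^2/10$. Hence the conditional density of $\PP$ on $\cQ$ varies by a factor of at most $2$.

\begin{lem}\label{meas}
Let $k\in\Z^{\fL_+}$ with $0<|k|\le\rho^{-2}$. The points of $\cQ$ for which $k$ is resonant at $(M,c_n(M,u))$ form a set of Lebesgue measure at most $C\rho^4|\cQ|$.
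\end{lem}

\begin{proof}
The blocks of $A_n(M,c_n)$ have the same eigenvalues as those of $T+F_n$. Let $f$ be the map which sends $(M_j)_{j\le J_+}$ to the blocks $j\le J_+$ of $F_n$. By \eqref{F} and Cauchy's estimate, on the $\rho^2/4$-neighbourhood of $\cQ$ in $\mathcal S$,
\[
\|Df-\id\|\le\tfrac1{10},\qquad\|D^2f\|\le C\rho^{-2},
\]
where now $D$ is the derivative in $\mathcal S$. Thus $f$ is injective and $f^{-1}$ is $\frac{10}9$-Lipschitz.

Let $\cQ'$ be obtained by lengthening every side of $\cQ$ by $2\rho^5$ at both ends. Then $|\cQ'|\le2|\cQ|$. By the contraction principle, the ball of radius $\rho^5$ about any point of $f(\cQ)$ lies in $f(\cQ')$. On such a ball, $\log\det Df^{-1}$ varies by at most $C\rho^3\dim\mathcal S<\log2$. By \eqref{F} and Weyl's inequality, the ordered eigenvalues of the blocks $j>J_+$ are $\frac19$-Lipschitz functions of the new variable $Z=f(M)$.

Describe each $Z_j$ by its eigenbasis and its ordered eigenvalues $x_{j,\iota}$. Choose a block $j$ in which $k$ does not vanish, and let $\iota_0$ be the largest $\iota$ with $k_{j,\iota}\ne0$. Consider the lines along which $t$ is added to $x_{j,\iota}$ for all $\iota\ge\iota_0$, while the other eigenvalues and all eigenbases stay fixed. Increasing $t$ preserves the order and does not decrease $\operatorname{Van}(Z_j)$. The slope of $k\cdot\omega^*$ is the non-zero integer $k_{j,\iota_0}$.

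On one such line, Lebesgue measure on $\cQ'$ has density proportional to
\[
\varphi(t)=\mathbf 1_{f(\cQ')}\,\det Df^{-1}\prod_{j\le J_+}\operatorname{Van}(Z_j).
\]
Let $\mathfrak R$ be the set of $t$ that correspond to points of $\cQ$ where $k$ is resonant. For $t\in\mathfrak R$ we have $\varphi\ge\varphi(t)/2$ on $[t,t+\rho^5]$. Averaging over this interval and using Fubini's theorem, we get
\begin{equation}\label{line}
\int_{\mathfrak R}\varphi\le2\rho^{-5}\sup_{|I|=\rho^5}|\mathfrak R\cap I|\int\varphi ,
\end{equation}
where $I$ ranges over intervals. It suffices to show that $|\mathfrak R\cap I|\le C\rho^9$, and then to integrate \eqref{line} over the lines.

Suppose that $I$ meets $\mathfrak R$, and restrict it to the part where the eigenvalues are ordered. On $I$, each function $k\cdot\omega^*+\nu+\nu'$ is monotone with slope at least $\frac12$ in absolute value, and its oscillation is less than $1$. So it is within $\vartheta$ of $\Z$ on a set of length at most $C\vartheta$, for any $\vartheta>0$. An element of $\Lambda^*$ from the block $i$ is within $i^{-\beta}$ of $\Z$; assign the block number $0$ to $\nu=0$. Put
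\[
J'=\rho^{-9/\beta},\qquad J''=\rho^{-(9+9\chi)/\beta}.
\]
Let $\nu,\nu'$ give a resonance, and let their block numbers be $i\le i'$. There are three cases.

If $i>J'$, then $k\cdot\omega^*$ is within $3\rho^9$ of $\Z$.

If $i\le J'$ and $i'>J''$, then $k\cdot\omega^*+\nu$ is within $2\rho^{9+9\chi}$ of $\Z$. There are at most $3\rho^{-9\chi}$ choices of $\nu$.

Otherwise $i,i'\le J''$. There are at most $9\rho^{-18\chi(1+\chi)}$ such pairs, and each contributes length at most $C\gamma\le C\rho^{45\chi^2}$.

Since $\chi\ge1$, each case contributes at most $C\rho^9$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kam}(1)]
Conditionally on $(M,u)$ lying in a given regular retained cell of level $n$, each $k$ is resonant with probability at most $\rho^3$. The weight $\mu$ is the same at all points of the cell, so \eqref{mu} gives
\[
\mathbb E\sum_{k\text{ resonant}}\mu(k)^q\le\rho^3 .
\]
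By Markov's inequality, the second condition in \eqref{NR} fails with conditional probability at most $\rho$. The first fails with conditional probability at most $\rho^3\#\fL_+\le\rho$. A point that satisfies \eqref{NR} lies in a retained cell of level $n+1$. Together with \eqref{irr}, this yields
\[
\PP\{(M,u)\notin\mathcal G_0\}\le\sum_n\big(2\rho_n+C\rho_n^{1-q}\big)\le\rho_0^{1/3}=\delta^{q/3}.
\]
Suppose now that $(M,u)\in\mathcal G_0$ and $k\cdot\omega=0$ for a fixed finitely supported integer vector $k\ne0$. By \eqref{om}, $k$ is resonant at every sufficiently large level $n$. This event has probability at most $\rho_n^3+C\rho_n^{1-q}$ for all large $n$, hence zero. There are countably many $k$, so $\PP\{(M,u)\in\mathcal G_0\setminus\mathcal G\}=0$.
\end{proof}

\subsection{Vanishing amplitudes}

\begin{proof}[Proof of Theorem \ref{kam}(3)]
Fix $M$ and $a\in\fL$. Choose $n_0$ with $a\in\fL_{n_0}$, and fix a retained cell of level $n_0$. It determines the vector $\mathbf e=(e_a,e_a)$. Let $\mathcal N$ be the Borel set of $u$ such that $(M,u)$ lies in this cell and in $\mathcal G$, and $c_a^+=0$. It suffices to prove that $\mathfrak m(\mathcal N)=0$.

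Suppose that $u$ and $u'=u+t\mathbf e$ belong to $\mathcal N$ and give the same cell of level $n\ge n_0$. Since $\Phi^n(c_n(M,u))=u$, and likewise for $u'$, \eqref{lip} gives
\[
\|c_n(M,u')-c_n(M,u)-t\mathbf e\|_{s_1}\le\tfrac14\|t\mathbf e\|_{s_1}.
\]
Hence the $(a,+)$ coordinates of $c_n(M,u')$ and $c_n(M,u)$ differ by at least $|t|/2$. By \eqref{clim}, both have modulus at most $2\ve_n^{1/2}$. Therefore $|t|\le8\ve_n^{1/2}$.

A line parallel to $\mathbf e$ meets at most $C_{a,s}\,\rho_n^{-2}$ cells of level $n$, because only the coordinates of one block vary along it. Its intersection with $\mathcal N$ thus has length at most $8C_{a,s}\,\rho_n^{-2}\ve_n^{1/2}$, which tends to $0$. By Fubini's theorem, $\mathfrak m(\mathcal N-t\mathbf e)=0$ for almost every $t$. Quasi-invariance gives $\mathfrak m(\mathcal N)=0$.
\end{proof}

\section{Appendix}

We use two standard facts on Hermite expansions; see for example \cite{GIP,Th}. First, if $2l$ is a non-negative integer, then
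\begin{equation}\label{equiv}
\|f\|_{\cH^l}\asymp\sum_{|\alpha|+|\alpha'|\le2l}\|x^{\alpha'}\partial^\alpha f\|_{L^2}.
\end{equation}
With the embedding $H^d(\R^d)\subset L^\infty$, this gives
\begin{equation}\label{bern}
\|\langle x\rangle\partial^\alpha\Delta_mf\|_{L^\infty}\le C_\alpha2^{m(|\alpha|/2+d)}\|\Delta_mf\|_{L^2}.
\end{equation}
Second, the normalized Hermite functions $\psi_n$ on $\R$ satisfy $\|\psi_n\|_{L^\infty}\le C(1+n)^{-1/12}$. The following consequence is a weak form of known local estimates.

\begin{lem}\label{loc}
For $f\in E_j\otimes\mathbb C$ we have $\|\langle x\rangle^{-1}f\|_{L^2}\le C_d\,j^{-1/12}\|f\|_{L^2}$.
\end{lem}

\begin{proof}
Write $f=\sum_{|\alpha|=j-1}f_\alpha\,\psi_{\alpha_1}\otimes\dots\otimes\psi_{\alpha_d}$. Split the sum into $d$ parts $f^{(i)}$, according to the first $i$ with $\alpha_i\ge(j-1)/d$. The other components of $\alpha$ determine $\alpha_i$. Orthogonality in the variables other than $x_i$ therefore gives
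\[
\int\langle x_i\rangle^{-2}|f^{(i)}|^2dx=\sum|f_\alpha|^2\int_\R\langle x_i\rangle^{-2}\psi_{\alpha_i}(x_i)^2dx_i\le C_d\,j^{-1/6}\|f\|_{L^2}^2 ,
\]
where the sum runs over the $\alpha$ that occur in $f^{(i)}$. Since $\langle x\rangle\ge\langle x_i\rangle$, the triangle inequality finishes the proof.
\end{proof}

\end{document}
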